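\documentclass[a4paper,12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cM}{\mathcal M}
\newcommand{\cN}{\mathcal N}
\newcommand{\Nrd}{\operatorname{Nrd}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\rad}{\operatorname{rad}}

\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Prop}[Theorem]{Proposition}
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Cor}[Theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{example}[Theorem]{Example}
\numberwithin{equation}{section}

\begin{document}
\title{Integral points on the sphere in almost every cap}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the integral points on the sphere $x_1^2+x_2^2+x_3^2=n$ equidistribute in almost every cap of normalised area $n^{-1/2+\epsilon}$, as $n\to\infty$ through all $n\not\equiv 0,4,7 \pmod 8$. The exponent is optimal. This was known only under the Lindel\"of hypothesis or under a further congruence condition on $n$. For squarefree $n$ we reach much smaller caps, and under Linnik's condition it suffices that the expected number of points tends to infinity. We prove the analogous results for Heegner points. The proof combines spectral bounds for averaging operators with a sieve estimate for pairs of points, and uses the recent zero-free half-plane for Dirichlet $L$-functions.
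\end{abstract}

\maketitle

\section{Introduction}

Linnik's problem asks how the solutions
$$
\cE_n:=\{x\in\Z^3:\ |x|^2=n\}
$$
fill the unit sphere $S^2$ after the rescaling $\hat x:=x/\sqrt n$. We call $n$ \emph{admissible} if $n\not\equiv0,4,7\pmod 8$. In this case $N_n:=|\cE_n|=n^{1/2+o(1)}$. Let $\sigma$ be the invariant probability measure on $S^2$. For $\Omega\subset S^2$ we write
$$
Z_n(\Omega):=|\{x\in\cE_n:\ \hat x\in\Omega\}|,\qquad \lambda:=N_n\,\sigma(\Omega)
$$
for the actual and the expected number of points in $\Omega$. Two results frame our problem. The first treats a fixed cap. It removed a congruence condition from the work of Linnik \cite{Lin}.

\begin{Theorem}[Duke, Schulze-Pillot \cite{Duke,DS}; Golubeva, Fomenko \cite{GF}]
For a fixed cap $\Omega$, we have $Z_n(\Omega)\sim\lambda$ as $n\to\infty$ through admissible integers.
\end{Theorem}

Now let $\Omega$ shrink with $n$, and place it at random. If $\lambda\to0$, then almost all of its rotated copies are empty. On the other hand, if
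$$
V_n(\Omega):=\int_{{\rm SO}(3)}\left(\frac{Z_n(g\Omega)}{\lambda}-1\right)^2dg
$$
tends to zero, then almost all of them contain $(1+o(1))\lambda$ points. The second result shows, conditionally, that this happens just above the trivial threshold.

\begin{Theorem}[Bourgain, Rudnick, Sarnak \cite{BRS2}]\label{th:brs}
Assume the Lindel\"of hypothesis for ${\rm GL}_2$ $L$-functions over $\Q$. Then $V_n(\Omega)\ll_\epsilon n^\epsilon/\lambda$ for squarefree admissible $n$ and caps $\Omega$. In particular, $V_n(\Omega)\to0$ when $\lambda\ge n^{\epsilon}$.
\end{Theorem}

\vspace{0.2cm}

Our purpose is to prove the last conclusion for all admissible $n$ without the Lindel\"of hypothesis. We also treat
\begin{itemize}
\item caps in which the expected number of points is far below $n^\epsilon$,
\item Heegner points on the modular surface.
\end{itemize}
Humphries and Radziwi\l\l\ \cite{HR} proved unconditional equidistribution down to the optimal area for almost every \emph{annulus} of inner radius at least $n^{-1/12+\epsilon}$, and for closed geodesics in almost every ball. They point out that their method gives no such result for caps, or for Heegner points in balls. For caps they reach the area $n^{-1/12+\epsilon}$, that is, $\lambda\ge n^{5/12+\epsilon}$, with an arbitrary centre. The work closest to ours is that of Ellenberg, Michel and Venkatesh \cite{EMV}. Using Linnik's ergodic method, they come within a factor $n^\epsilon$ of the optimal scale, but they need Linnik's condition $n\equiv\pm1\pmod5$. Shubin \cite{Shu} sharpened Theorem \ref{th:brs} under the Riemann hypothesis for automorphic $L$-functions.

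We use one input that is so far available only as a preprint: the zero-free half-plane for Dirichlet $L$-functions \cite{OAI}, stated as Theorem \ref{th:qrh} below. It enters only through Lemma \ref{l:primes}. We need nothing about the zeros or central values of $L$-functions of higher degree.

The following special cases show the scope of the results.

\begin{example}\label{example}
Let $\Omega_n$ be a sequence of caps.
\begin{enumerate}
\item[(i)] Let $n\to\infty$ through admissible integers, and let $\Omega_n$ have radius at least $n^{-1/4+\epsilon}$. Then $Z_n(g\Omega_n)\sim\lambda$ for all $g$ outside a set of measure $o(1)$.

The exponent is optimal, since almost all caps of radius $n^{-1/4-\epsilon}$ are empty.

\item[(ii)] Let $n\to\infty$ through squarefree admissible integers $n\equiv\pm1\pmod 5$. Then the same conclusion holds whenever $\lambda\to\infty$, however slowly.

No fixed lower bound on $\lambda$ would suffice, since $Z_n$ takes integer values.
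\end{enumerate}
\end{example}

We fix a semialgebraic family $\cF$ of subsets of $S^2$, for instance the family of all caps and annuli. Implied constants may depend on $\cF$, and $c$ denotes a positive absolute constant. Let $\ell_n$ be the least odd prime $\ell$ with $\left(\frac{-n}{\ell}\right)=1$.

\begin{Theorem}\label{th:main1}
Let $n$ be squarefree and admissible, and let $\Omega\in\cF$ satisfy $\lambda\ge2$. Then
\begin{equation}\label{eq:main}
V_n(\Omega)\ll\min\left\{\frac{\log\ell_n}{\log\lambda},\ \exp\left(-c\,\frac{\log\lambda}{\log\log 3n}\right)\right\}.
\end{equation}
\end{Theorem}

Thus equidistribution holds in almost every cap once $\lambda$ exceeds every fixed power of $\log n$. When $\ell_n$ is bounded, it holds at the sharp threshold $\lambda\to\infty$. In the range of Theorem \ref{th:brs}, the assumption that $n$ is squarefree can be dropped.

\begin{Theorem}\label{th:main2}
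Let $\epsilon>0$, let $n$ be admissible, and let $\Omega\in\cF$ satisfy $\lambda\ge n^\epsilon$. Then
$$
V_n(\Omega)\ll_\epsilon\exp\left(-c\,\frac{\log\lambda}{\log\log 3n}\right).
$$
\end{Theorem}

For a fundamental discriminant $D<-4$, let $\mathcal H_D$ be the set of roots in the upper half-plane of the integral binary quadratic forms of discriminant $D$. Let $h(D)$ be the class number, and write $\Q(\sqrt D)=\Q(\sqrt{-n})$ with $n$ squarefree.

\begin{Theorem}\label{th:main3}
Let $\Omega$ belong to a fixed semialgebraic family of subsets of a fixed ball in the upper half-plane. Suppose that $\lambda:=\frac3\pi h(D)\operatorname{area}(\Omega)\ge2$. Then
$$
\int_{{\rm PSL}_2(\Z)\backslash{\rm PSL}_2(\R)}\left(\frac{|\mathcal H_D\cap g\Omega|}{\lambda}-1\right)^2dg
$$
satisfies the bound \eqref{eq:main}.
\end{Theorem}

Bourgain, Rudnick and Sarnak \cite{BRS1,BRS2} also conjectured an asymptotic formula for Ripley's statistic, which counts close pairs. They proved an upper bound of the right order under the Riemann hypothesis. We obtain the formula down to nearly the mean spacing $N_n^{-1/2}$.

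\begin{Cor}\label{c:ripley}
Let $n\to\infty$ through squarefree admissible integers, and let $r=r_n\le2$ satisfy $\log(N_nr^2)/\log\ell_n\to+\infty$. Then
$$
|\{(x,y)\in\cE_n^2:\ x\ne y,\ |\hat x-\hat y|\le r\}|\sim N_n^2r^2/4 .
$$
The condition on $r$ holds whenever $\log(N_nr^2)/\log\log n\to+\infty$.
\end{Cor}

Finally, we give a theorem of Jarn\'ik type along an arbitrary infinite set $\cN$ of admissible integers. Let $\mathcal W(\cN,\alpha)$ be the set of $\xi\in S^2$ such that $|\xi-\hat x|\le n^{-\alpha}$ has a solution $x\in\cE_n$ for infinitely many $n\in\cN$.

\begin{Theorem}\label{th:main4}
If $\alpha<1/4$, then $\mathcal W(\cN,\alpha)$ has full measure. If $\alpha\ge1/4$, then its Hausdorff dimension is at least $1/(2\alpha)$, with equality when $\sum_{n\in\cN}n^{-\epsilon}<\infty$ for every $\epsilon>0$.
\end{Theorem}

We do not prove the stronger conjecture $V_n(\Omega)\sim1/\lambda$ of \cite{BRS2}, and our saving is smaller than any fixed power of $\lambda$. We also do not reach the threshold $\lambda\to\infty$ when $\ell_n$ is unbounded.

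\vspace{0.2cm}

Our starting point is the method of Ghosh, Gorodnik and Nevo \cite{GGN}. They dualise an approximation problem to a shrinking target problem on an automorphic quotient. They control the latter by the $L^2$-norm of an averaging operator, which does not depend on the size or shape of the target. Their points fill out Hecke orbits, whereas $\cE_n$ does not: of the $p+1$ neighbours of a point at a split prime $p$, only two remain in $\cE_n$. We average over these neighbours alone, and compare with the full Hecke average by the Cauchy--Schwarz inequality. The cost is a count of pairs of points. The gain is only the number of divisors of an auxiliary integer $m\le\lambda$, so the count must be sharp up to a constant factor.

Moving along split primes and counting pairs is Linnik's idea, and it was combined with expansion in \cite{EMV}. Averaging over small ideals before applying Cauchy--Schwarz appears in \cite{Ven}. Sieve bounds for such pairs were used in \cite{BRS2} and \cite{Kh}.

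\section{Notation}\label{sec:not}

Until Section \ref{sec:gen}, $n$ is squarefree. Let $\chi$ be the quadratic character of $\Q(\sqrt{-n})$. We write $\omega(m)$, $\tau(m)$ and $\rad(m)$ for the number of prime factors, the number of divisors and the radical of $m$. We treat two cases together:
\begin{enumerate}
\item[(S)] $B$ is the algebra of rational Hamilton quaternions, $O$ is the Hurwitz order, and $n$ is admissible;
\item[(H)] $B={\rm M}_2(\Q)$ and $O={\rm M}_2(\Z)$.
\end{enumerate}
The standard facts on orders used below can be found in \cite{Vig}.

The groups $G=(B\otimes\R)^\times/\R^\times$ and $G_\Q=B^\times/\Q^\times$ act by conjugation. The group $G$ is transitive on
$$
X=\{\xi\in B\otimes\R:\ \xi^2=-1\}.
$$
This is $S^2$ in case (S). In case (H) it is a two-sheeted hyperboloid, identified with $\mathbb C\setminus\R$. The group $G_\Q$ is transitive on the set $\cM$ of maximal orders of $B$. The stabiliser $\Gamma$ of $O$ is the rotation group of the cube in case (S), and ${\rm PGL}_2(\Z)$ in case (H). We normalise the Haar measure of $G$ so that $Y=\Gamma\backslash G$ has volume one. The invariant measure $\nu$ on $X$ is defined by $\nu(\Omega)=\vol\{g:\xi\in g\Omega\}$, for any $\xi\in X$.

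The maximal orders of $B\otimes\Q_p$ are the vertices of a $(p+1)$-regular tree $\mathcal T_p$, except that $\mathcal T_2$ is a point in case (S). Localisation identifies $\cM$ with the restricted product of the $\mathcal T_p$. We put
$$
\delta(O',O'')=\prod_p p^{\operatorname{dist}(O'_p,O''_p)}.
$$
For odd $m$, the number of $O'$ with $\delta(O,O')=m$ is $P(m)=m\prod_{p|m}(1+1/p)$.

Let $x\in B$ satisfy $x^2=-n$. We denote by $C_p(x)\subset\mathcal T_p$ the set of orders that contain the ring of integers of $\Q(x)$. Unless $\mathcal T_p$ is a point, $C_p(x)$ is a vertex, an edge, or a line, according as $\chi(p)=-1$, $0$ or $1$. For $O'\in\cM$, let $\cE(O')$ be the set of such $x$ with $O'_p\in C_p(x)$ for all $p$. In case (S), $\cE(O)=\cE_n$. In case (H), the points $\hat x=x/\sqrt n$ with $x\in\cE(O)$ are the Heegner points and their complex conjugates.

Let $\Omega\subset X$ be as in Theorem \ref{th:main1} or \ref{th:main3}, with $\nu(\Omega)>0$. The function
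$$
Z(g)=|\{x\in\cE(O):\ \hat x\in g\Omega\}|
$$
lives on $Y$, and its mean is $\lambda$. Unfolding and the class number formulas of Gauss and Dirichlet give
\begin{equation}\label{eq:class}
\lambda=h\,\nu(\Omega),\qquad h:=\sum_{x\in\Gamma\backslash\cE(O)}|\Gamma_x|^{-1}\asymp\sqrt n\,L(1,\chi)\ll\sqrt n\log3n .
\end{equation}
In both cases the quantity to be estimated is $V:=\|Z/\lambda-1\|^2_{L^2(Y)}$.

\section{Pairs of points}\label{sec:pairs}

We begin with the information on $\chi$ that we need.

\begin{Theorem}[\cite{OAI}, Th.~1.1]\label{th:qrh}
No Dirichlet $L$-function has a zero with ${\rm Re}(s)>7/8$.
\end{Theorem}

\begin{Lemma}\label{l:primes}
{\rm(i)} We have $L(1,\chi)\asymp\exp\big(\sum_{p\le n^{1/9}}\chi(p)/p\big)\gg1/\log3n$.

{\rm(ii)} For large $n$ and $M=(\log n)^{17}$, at least $\log n$ primes in $(M,2M]$ satisfy $\chi(p)=1$.
\end{Lemma}

\begin{proof}
Theorem \ref{th:qrh} and the explicit formula \cite[\S\S19--20]{Dav} give
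$$
\sum_{p\le T}\chi(p)\log p\ll T^{7/8}\log^2(4nT).
$$
By partial summation, $\sum_{p>n^{1/9}}\chi(p)/p=O(1)$. Together with Mertens' theorem, this proves (i). The same estimate gives $\sum_{M<p\le2M}(1+\chi(p))\log p\sim M$. The ramified primes contribute at most $\log4n$ to this sum, and (ii) follows.
\end{proof}

We call a positive integer $m$ \emph{split} if it is odd and $\chi(p)=1$ for all $p\mid m$. Fix such an $m$. A \emph{segment} is an ordered pair $s=(s_1,s_m)$ of maximal orders with $\delta(s_1,s_m)=m$. For $d\mid m$, let $s_d$ be the order with $\delta(s_1,s_d)=d$ and $\delta(s_d,s_m)=m/d$. We set $\cE(s)=\cE(s_1)\cap\cE(s_m)$. Since the sets $C_p(x)$ are connected, $\cE(s)\subset\cE(s_d)$ for all $d\mid m$.

For $x,y\in\cE(s)$, the reduced norm $t=\Nrd(x-y)=2n+\tr(xy)$ is an integer. Put
$$
\Delta(t):=t(4n-t)=4n^2-\tr(xy)^2 .
$$
The norm form on elements of trace zero has signature $(3,0)$ or $(1,2)$, so $\Delta(t)=0$ only if $y=\pm x$. For $\Delta(t)\neq0$, let $R_m(t)$ be the number of $G_\Q$-orbits of triples $(s,x,y)$ with $x,y\in\cE(s)$ and $\Nrd(x-y)=t$.

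When $m\mid\Delta(t)\ne0$, we write $v=v_p(\Delta(t)/m)$ and define weights $w_p(t)$ as follows:
\begin{itemize}
\item if $p=2$ or $\chi(p)=1$, then $w_p=v+1$;
\item if $p$ is odd and $\chi(p)=-1$, then $w_p=0$ for $v=1$, and $w_p=1$ otherwise;
\item if $p$ is odd and $p\mid n$, then $w_p=1$ for $v=0$; $w_p=0$ if $v=2$ and $-\Delta(t)/p^2$ is a nonresidue modulo $p$; and $w_p=2$ otherwise.
\end{itemize}
The next lemma is a version, with level structure, of the classical count of pairs due to Venkov and Pall (cf.\ \cite{BRS2,EMV}).

\begin{Lemma}\label{l:pairs}
We have $R_m(t)=0$ unless $m\mid\Delta(t)$, and in that case
$$
R_m(t)\le2^{\omega(m)}\prod_pw_p(t).
$$
\end{Lemma}

\begin{proof}
Suppose that a triple $(s,x,y)$ exists, and write $\Delta=\Delta(t)$. The element $y'=y+\frac{\tr(xy)}{2n}x$ anticommutes with $x$, and $y'^2=-\Delta/(4n)$. This has two consequences.

First, $1,x,y',xy'$ is a basis of $B$ whose multiplication table depends only on $n$ and $t$. By the Skolem--Noether theorem, $G_\Q$ acts simply transitively on the pairs $(x,y)$ with these invariants. So $R_m(t)$ is the number of segments $s$ with $x,y\in\cE(s)$, for one fixed pair. This number is a product of local factors. For $p^k\,\|\,m$, $k\ge1$, the factor is the number of oriented paths with $k$ edges in $C_p(x)\cap C_p(y)$. For $p\nmid m$ it is the number of vertices of this set.

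Second, $B$ splits at every odd $p$, and the Hilbert symbol $(-n,n)_p$ is trivial. Hence
\begin{equation}\label{eq:hilb}
(-n,-\Delta)_p=1\qquad\text{for all odd }p.
\end{equation}

The set $C_p(x)\cap C_p(y)$ is a path. If it contains $j\ge1$ consecutive edges, then in a suitable basis $x$ and $y$ are integral matrices that are upper triangular modulo $p^j$. Their diagonals are $(a,-a)$ and $(b,-b)$, where $a^2\equiv b^2\equiv-n$. Thus $\tr(xy)^2\equiv4a^2b^2\equiv4n^2\pmod{p^j}$. So the path has at most $v_p(\Delta)$ edges.

It follows that $m\mid\Delta$, and that the factor at $p\mid m$ is at most $2(v+1)$. The factor at any other prime is at most $v+1$. It is at most $1$ if $\chi(p)=-1$, and at most $2$ if $p\mid n$. Finally, the cases in which $w_p=0$ are excluded by \eqref{eq:hilb}.
\end{proof}

We now average the weights. The argument is that of Erd\H os and Shiu \cite{Erd,Shiu}; see \cite{Hen} for general theorems of this kind. We include it because our weights at the primes dividing $n$ are not functions of $v$ alone.

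\begin{Prop}\label{p:sieve}
Let $H=\lceil n^{1/3}\rceil$, and suppose that $m\mid\Delta(t_0)$. Let $t$ run over $H$ consecutive terms of the progression $t_0+m\Z$, all satisfying $|t|\le An$, and omit those with $\Delta(t)=0$. Then
$$
\sum_t\prod_pw_p(t)\ll_A H\,L(1,\chi)^2 .
$$
\end{Prop}

\begin{proof}
We may assume that $n$ is large. Put $z=n^{1/9}$, $t=t_0+mu$ and $Q(u)=\Delta(t)/m\in\Z[u]$, so that $|Q(u)|\le z^{20}$. Regard $w_p$ as a function of $u\in\Z_p$, and let $v=v_p(Q(u))$. Then $w_p=1$ if $v=0$, we always have $w_p\le v+1$, and $w_p$ depends only on $u$ modulo $p^{v+1}$.

\emph{Local densities.} The numbers $t$ and $4n-t$ are not both divisible by $p^{v_p(4n)+1}$. For $p\mid m$, the polynomial $Q$ is linear and nonconstant modulo $p$. Therefore $Q$ has at most $\min(2,p-1)$ roots modulo $p$, and
\begin{equation}\label{eq:dens}
\operatorname{meas}\{u\in\Z_p:\ p^j\mid Q(u)\}\ll(p,n)\,p^{-j}.
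\end{equation}
Let $e_p(j)$ be the integral of $w_p$ over $\{v=j\}$, and let $E_p=\sum_{j\ge0}e_p(j)$. Note that $E_p\ge e_p(0)\ge\max(1/3,1-2/p)$. We claim that
\begin{equation}\label{eq:Ep}
E_p\le1+2\chi(p)/p+O(p^{-2}).
\end{equation}
For $p=2$ this follows from \eqref{eq:dens}. For $p\mid m$ we have $E_p=1+1/(p-1)$. For $p\nmid2nm$ the set $\{v\ge j\}$ has measure $2p^{-j}$ when $j\ge1$, which gives the claim for both signs of $\chi(p)$. For odd $p\mid n$, we have $v>0$ exactly when $t=pb$. Then $-\Delta/p^2=b(b-4n/p)$ is a nonresidue for $(p-1)/2$ classes $b$ modulo $p$. Hence $E_p=1-1/p+(p+1)/p^2=1+p^{-2}$.

By \eqref{eq:Ep} and Lemma \ref{l:primes}(i),
\begin{equation}\label{eq:prod}
\prod_{p\le z}E_p\ll L(1,\chi)^2 .
\end{equation}

\emph{Large prime powers.} Let $\eta=e^{-400}$. Call $u$ exceptional if $p^j\mid Q(u)$ for some $p\le z^{1/2}$ and $j\ge2$ with $p^j>z^\eta$. For each $p$, the least such $j$ satisfies $p^j\le z\le H$. By \eqref{eq:dens}, the number of exceptional $u$ is
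$$
\ll H\sum_p\min(z^{-\eta},p^{-2})+H\sum_{p|n}z^{-\eta/2}\ll Hz^{-\eta/2}\log n .
$$
Since $\prod_pw_p\le\tau(|Q(u)|)$, they contribute $O(Hz^{-\eta/3})$. This is acceptable by Lemma \ref{l:primes}(i).

\emph{The remaining terms.} Let $q$ be the least prime such that the part of $|Q(u)|$ composed of primes $\le q$ exceeds $z$. Put $q=\infty$ if there is none. Let $a\le z$ be the part composed of primes $<q$. Define the integer $r\ge0$ by $z^{1/(r+1)}<q\le z^{1/r}$, where $z^{1/0}=\infty$. The number $|Q(u)|/a$ has at most $20(r+1)$ prime factors, counted with multiplicity. Thus
$$
\prod_pw_p\le2^{20(r+1)}\prod_{p|a}w_p .
$$

Suppose that $r\ge2$. As $u$ is not exceptional, the $q$-part of $Q(u)$ is at most $z^{1/2}$, and so $a>z^{1/2}$. Moreover $q>e^{400}$, since otherwise $a$ would be a product of at most $e^{400}/2$ prime powers, each at most $z^\eta$. Hence $\theta:=40r/\log z\le1/10$. For $r\le1$ we put $\theta=0$. In all cases,
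\begin{equation}\label{eq:rankin}
1\ll e^{-20r}a^\theta .
\end{equation}

Fix $r$ and $a$. The conditions $v_p(Q(u))=v_p(a)$ for $p\mid a$, and the weights at these primes, depend only on $u$ modulo $a\rad(a)\le z^2$. Each residue class contains $\asymp H/(a\rad(a))\ge z$ values of $u$. Those we are counting avoid the roots of $Q$ modulo every prime $p\le z^{1/(r+1)}$ with $p\nmid a$. The upper bound sieve \cite[Th.~2.2]{HalR} and Mertens' theorem show that their total weight is
$$
\ll2^{20r}(r+1)^2H\prod_{p|a}e_p(v_p(a))\prod_{p\le z,\ p\nmid a}e_p(0).
$$
We insert \eqref{eq:rankin} and sum over all $a$ composed of primes $\le\min(z,z^{1/r})$. Since $E_p\ge1/3$, the contribution of $r$ is
$$
\ll(2/e)^{20r}(r+1)^2H\Big(\prod_{p\le z}E_p\Big)\exp\Big(3\sum_{p\le z^{1/r}}\sum_{j\ge1}e_p(j)(p^{j\theta}-1)\Big).
$$
The double sum vanishes for $r\le1$. For $r\ge2$ we have $p^\theta\le e^{40}$. Also $e_p(j)\ll1/p$ for $1\le j\le3$, and $e_p(j)\ll jp^{1-j}$ for $j\ge4$. So the inner sum is $\ll\theta(\log p)/p+p^{-2}$, and the double sum is $O(1)$. Summing over $r$ and using \eqref{eq:prod} completes the proof.
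\end{proof}

\section{Averaging operators}\label{sec:avg}

For a function $f$ on $Y$ and $O'=\gamma O\gamma^{-1}\in\cM$, we put $f(O',g)=f(\gamma^{-1}g)$. For example, $Z(O',g)$ counts the $x\in\cE(O')$ with $\hat x\in g\Omega$. For odd $m$, we define the averaging operator
$$
A_mf(g)=\frac1{P(m)}\sum_{\delta(O,O')=m}f(O',g).
$$
It is the product of the commuting operators $A_{p^k}$, $p^k\,\|\,m$. Let $L^2_0(Y)$ be the space of functions of mean zero. The spectral input is the following form of the known bounds towards the Ramanujan conjecture. In case (S) it follows from Deligne's theorem and the Jacquet--Langlands correspondence.

\begin{Theorem}[see \cite{LPS} and \cite{KS}]\label{th:gap}
For odd $p$ and $j\ge1$, the norm of $A_{p^j}$ on $L^2_0(Y)$ is at most $(j+1)p^{-j(1/2-\vartheta)}$, where $\vartheta=0$ in case {\rm(S)} and $\vartheta=7/64$ in case {\rm(H)}.
\end{Theorem}

Let $m$ be split, and let $\Phi(s,g)$ be a $G_\Q$-invariant function of a segment $s$ and of $g\in G$. Write $\Gamma_s$ for the stabiliser of $s$ in $G_\Q$. For $\Phi$ nonnegative or integrable, we set
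$$
I(\Phi)=\sum_{s\bmod G_\Q}\ \int_{\Gamma_s\backslash G}\Phi(s,g)\,dg .
$$
Fix $d\mid m$. Since $G_\Q$ is transitive on $\cM$, the $G_\Q$-orbits of segments correspond to the $\Gamma$-orbits of segments with $s_d=O$. Unfolding gives
\begin{equation}\label{eq:unfold}
I(\Phi)=\int_Y\sum_{s:\,s_d=O}\Phi(s,g)\,dg\qquad\text{for every }d\mid m.
\end{equation}
There are $P(m)$ segments with $s_d=O$. Given $x\in\cE(O)$, exactly $2^{\omega(m)}$ of them satisfy $x\in\cE(s)$. Indeed, at each $p\mid m$ one only has to choose an orientation of the line $C_p(x)$. Hence the function
$$
F(s,g)=|\{x\in\cE(s):\ \hat x\in g\Omega\}|
$$
satisfies
\begin{equation}\label{eq:marg}
\sum_{s:\,s_d=O}F(s,g)=2^{\omega(m)}Z(g)\qquad\text{for every }d\mid m.
\end{equation}

\begin{Prop}\label{p:second}
If $m\le\max(1,\lambda)$ is split, then $I(F^2)\ll4^{\omega(m)}(\lambda^2/m+\lambda)$.
\end{Prop}

\begin{proof}
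We expand $F^2$ as a sum over pairs $(x,y)$. By \eqref{eq:unfold} and \eqref{eq:marg}, the pairs with $y=\pm x$ contribute at most $2I(F)=2^{\omega(m)+1}\lambda$. The other pairs have trivial stabiliser in $G_\Q$. After unfolding, they contribute $\sum_tR_m(t)\kappa(t)$, where
$$
\kappa(t)=\vol\{g\in G:\ \xi,\xi'\in g\Omega\}
$$
for any $\xi,\xi'\in X$ with $\Nrd(\xi-\xi')=t/n$. We put $\kappa(t)=0$ if there is no such pair.

Clearly $0\le\kappa\le\nu(\Omega)$, and $\kappa$ is supported in $|t|\ll n$. By Fubini's theorem, the integral of $\kappa(n\Nrd(\xi-\xi'))$ against $d\nu(\xi')$ is $\nu(\Omega)^2$. On the sphere and on the hyperboloid, the map $\xi'\mapsto\Nrd(\xi-\xi')$ sends $\nu$ to a constant multiple of Lebesgue measure on its range. Therefore
$$
\int_\R\kappa(t)\,dt\ll n\,\nu(\Omega)^2 .
$$
Next, $\kappa$ is the volume of the fibres of a semialgebraic family, parametrised by $t/n$ and $\Omega$. By \cite{CLR}, such volumes are definable in the o-minimal structure $\R_{\rm an,exp}$. So the number of intervals of monotonicity of $\kappa$ is bounded in terms of the family alone \cite{DM}. In particular, its total variation is $O(\nu(\Omega))$.

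Let $H=\lceil n^{1/3}\rceil$, and partition $\R$ into intervals $J$ of length $mH$. By \eqref{eq:class}, $mH\ll n$. The supremum of $\kappa$ on $J$ is at most its mean plus its oscillation, so
$$
H\sum_J\sup_J\kappa\ll\frac{n\,\nu(\Omega)^2}{m}+H\nu(\Omega).
$$
Since $m$ is coprime to $2n$, the condition $m\mid\Delta(t)$ defines $2^{\omega(m)}$ classes modulo $m$. Lemma \ref{l:pairs} and Proposition \ref{p:sieve} now give
$$
\sum_tR_m(t)\kappa(t)\ll4^{\omega(m)}L(1,\chi)^2\left(\frac{n\,\nu(\Omega)^2}{m}+H\nu(\Omega)\right).
$$
By \eqref{eq:class}, the right side is $\ll4^{\omega(m)}(\lambda^2/m+\lambda hH/n)$, and $hH\ll n$.
\end{proof}

Taking $m=1$, we see that $Z\in L^2(Y)$ and that
\begin{equation}\label{eq:crude}
V\ll1+1/\lambda .
\end{equation}
The spectral gap improves this bound by the number of divisors of $m$.

\begin{Prop}\label{p:gain}
There is an absolute constant $C$ such that, for every split $m\le\lambda$,
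$$
V\ll\frac1{\tau(m)}\prod_{p|m}\big(1+Cp^{-1/3}\big).
$$
\end{Prop}

\begin{proof}
Let $f=Z/\lambda-1\in L_0^2(Y)$, and put $f_d(s,g)=f(s_d,g)$ for $d\mid m$. Let $d,e\mid m$. As $s$ runs over the segments with $s_d=O$, the order $s_e$ is uniformly distributed among the orders at distance $[d,e]/(d,e)$ from $O$. So \eqref{eq:unfold} gives
$$
I(f_df_e)=P(m)\,\langle A_{[d,e]/(d,e)}f,f\rangle .
$$
We sum over $d$ and $e$, and apply Theorem \ref{th:gap} with $1/2-\vartheta\ge1/3$. This gives
\begin{equation}\label{eq:spec}
I\Big(\big(\sum_{d|m}f_d\big)^2\Big)\le P(m)\,V\,\tau(m)\prod_{p|m}\Big(1+2\sum_{j\ge1}(j+1)p^{-j/3}\Big).
\end{equation}
On the other hand, by \eqref{eq:unfold} and \eqref{eq:marg},
$$
I(Ff_d)=2^{\omega(m)}\int_YZf\,dg=2^{\omega(m)}\lambda V\qquad\text{for every }d\mid m.
$$
Summing over $d$ and applying the Cauchy--Schwarz inequality, we obtain
$$
4^{\omega(m)}\lambda^2\tau(m)^2V^2\le I(F^2)\,I\Big(\big(\sum_{d|m}f_d\big)^2\Big).
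$$
As $m\le\lambda$, Proposition \ref{p:second} gives $I(F^2)\ll4^{\omega(m)}\lambda^2/m$. The claim now follows from \eqref{eq:spec} and $P(m)/m=\prod_{p|m}(1+1/p)$.
\end{proof}

\subsection*{Proof of Theorems \ref{th:main1} and \ref{th:main3}}
First take $m=\ell_n^k$ with $k=\lfloor\log\lambda/\log\ell_n\rfloor$. Then $\tau(m)\ge\log\lambda/\log\ell_n$, and Proposition \ref{p:gain} gives the first bound in \eqref{eq:main}.

If $n$ is bounded, then so is $\lambda$, and the second bound follows from \eqref{eq:crude}. Let $n$ be large. Put $M=(\log n)^{17}$ and $k=\lfloor\log\lambda/\log2M\rfloor$. By \eqref{eq:class}, $k\le\log n$. By Lemma \ref{l:primes}(ii), we may take $m$ to be a product of $k$ distinct primes in $(M,2M]$ with $\chi(p)=1$. Then $m\le\lambda$, and the product in Proposition \ref{p:gain} is at most $\exp(CM^{-1/3}\log n)\ll1$. Hence
$$
V\ll2^{-k}\ll\exp(-c\log\lambda/\log\log3n).
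$$
Case (S) gives Theorem \ref{th:main1}, and case (H) gives Theorem \ref{th:main3}. \qed

\subsection*{Proof of Corollary \ref{c:ripley}}
Let $\Omega_a(\xi)=\{\xi'\in S^2:|\xi-\xi'|\le a\}$. Its measure is $\sigma_a=\min(1,a^2/4)$. Let $K$ be the number of pairs $(x,y)\in\cE_n^2$ with $|\hat x-\hat y|\le r$, including those with $x=y$. Fix $\beta\in(0,1)$, and put
$$
S(a)=\int_{S^2}Z_n(\Omega_a(\xi))\,Z_n(\Omega_{\beta r}(\xi))\,d\sigma(\xi)=\sum_{x,y\in\cE_n}\sigma\big(\Omega_a(\hat x)\cap\Omega_{\beta r}(\hat y)\big).
$$
By the triangle inequality,
$$
S((1-\beta)r)\le\sigma_{\beta r}K\le S((1+\beta)r).
$$
By Theorem \ref{th:main1} and the Cauchy--Schwarz inequality, $S(a)\sim N_n^2\sigma_a\sigma_{\beta r}$ for $a=(1\pm\beta)r$. Letting $\beta\to0$, we get $K\sim N_n^2r^2/4$. The $N_n$ pairs with $x=y$ are negligible, since $N_nr^2\to\infty$. The last assertion follows from Lemma \ref{l:primes}(ii). \qed

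\section{General radii}\label{sec:gen}

In this section we work in case (S). Write an admissible integer as $n=n_0b^2$ with $n_0$ squarefree. Then $b$ is odd and $n_0$ is admissible. The notation of Section \ref{sec:not} now refers to $n_0$, and we write $\lambda_0=N_{n_0}\sigma(\Omega)$. For odd $p$ and $k\ge0$, let
$$
U_{p,k}=\sum_{0\le j\le k,\ j\equiv k\,(2)}P(p^j)A_{p^j}.
$$
The following Hecke relation is classical. We recall its proof.

\begin{Lemma}\label{l:hecke}
The function $g\mapsto Z_n(g\Omega)$ equals $TZ$, where
$$
T=\prod_{p^k\|b}\big(U_{p,k}-\chi(p)U_{p,k-1}\big).
$$
\end{Lemma}

\begin{proof}
The points of $\cE_n$ are the elements $bx\in O$ with $x\in B$ and $x^2=-n_0$. For odd $p$, a vertex of $\mathcal T_p$ at distance $i$ from $C_p(x)$ meets $\Q_p[x]$ in the order of conductor $p^i$. So $bx\in O$ if and only if, for every $p$, the distance $i$ from $O_p$ to $C_p(x)$ is at most $k=v_p(b)$.

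Consider the vertices of $C_p(x)$ whose distance from $O_p$ is at most $k$ and congruent to $k$ modulo $2$. Whether $C_p(x)$ is a vertex, an edge or a line, their number is $\sum_{j=0}^{k-i}\chi(p)^j$. Subtracting $\chi(p)$ times the same count for $k-1$ leaves $1$ if $i\le k$, and $0$ otherwise. Now take the product over $p$, and sum over the $x$ with $\hat x\in g\Omega$.
\end{proof}

\subsection*{Proof of Theorem \ref{th:main2}}
Let $\eta>0$ be small in terms of $\epsilon$. Since $U_{p,k}1=1+p+\dots+p^k$, the operator $T$ multiplies constants by a number $\deg T$ with
$$
b\le\deg T\ll_\eta b^{1+\eta}.
$$
By Lemma \ref{l:hecke}, $\lambda=\lambda_0\deg T$. By Theorem \ref{th:gap} with $\vartheta=0$, the norm of $U_{p,k}$ on $L^2_0(Y)$ is at most $2(k+1)^2p^{k/2}$. So the norm of $T$ there is $\ll_\eta b^{(1+\eta)/2}$. Therefore
\begin{equation}\label{eq:transfer}
V_n(\Omega)=\frac{\|T(Z/\lambda_0-1)\|^2}{(\deg T)^2}\ll_\eta b^{-1+\eta}\,V_{n_0}(\Omega).
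\end{equation}
In view of \eqref{eq:crude}, we may assume that $n$ is large.

If $b\le\lambda^{1/2}$, then $\lambda_0\ge\lambda^{1/4}\ge2$. The result follows from \eqref{eq:transfer} and Theorem \ref{th:main1}, with a smaller $c$. If $b>\lambda^{1/2}$, then \eqref{eq:transfer} and \eqref{eq:crude} give
$$
V_n(\Omega)\ll_\eta b^{-1+\eta}+b^{2\eta}/\lambda\ll\lambda^{-1/3},
$$
because $b^2\le n\le\lambda^{1/\epsilon}$. This is stronger than required. \qed

\section{Hausdorff dimension}

Let $\mathcal H^s$ denote the $s$-dimensional Hausdorff measure on $S^2$. As in \cite{GGN}, we pass from measure to dimension by the Mass Transference Principle of Beresnevich and Velani. On the sphere it takes the following form.

\begin{Theorem}[\cite{BV}, Th.~3]\label{th:BV}
Let $0<s<2$, and let $\Omega_{r_i}(\xi_i)$ be a sequence of caps with $r_i\to0$. If $\limsup_i\Omega_{r_i^{s/2}}(\xi_i)$ has full measure, then
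$$
\mathcal H^s\big(\limsup_i\Omega_{r_i}(\xi_i)\big)=\infty.
$$
\end{Theorem}

\subsection*{Proof of Theorem \ref{th:main4}}
Let $\alpha<1/4$. For large $n$, a cap $\Omega$ of radius $n^{-\alpha}$ has $\lambda\ge n^\epsilon$ for some fixed $\epsilon>0$. The centres of the empty caps of this radius form a set of measure at most $V_n(\Omega)$, which tends to zero by Theorem \ref{th:main2}. So almost no point lies in all but finitely many of these sets, $n\in\cN$. Thus $\mathcal W(\cN,\alpha)$ has full measure.

Now let $\alpha\ge1/4$ and $0<s<1/(2\alpha)$. Then $\alpha s/2<1/4$, so $\mathcal W(\cN,\alpha s/2)$ has full measure. We apply Theorem \ref{th:BV} to the caps of radius $n^{-\alpha}$ about the points $\hat x$, where $x\in\cE_n$ and $n\in\cN$. It gives $\mathcal H^s(\mathcal W(\cN,\alpha))=\infty$, which proves the lower bound.

Finally, suppose that $\sum_{n\in\cN}n^{-\epsilon}<\infty$ for every $\epsilon>0$, and let $s>1/(2\alpha)$. Then $\sum_{n\in\cN}N_nn^{-\alpha s}<\infty$. The same caps, taken for large $n$, cover $\mathcal W(\cN,\alpha)$ and show that $\mathcal H^s(\mathcal W(\cN,\alpha))=0$. \qed

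\end{document}
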